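\documentclass[12pt]{amsart}
\usepackage{times,amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{rt}{Rigidity Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Free entropy dimension without deformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If a II$_1$ factor is elementarily equivalent to an ultraproduct of matrix algebras, then each of its weakly coarse deformations converges uniformly on the unit ball and is inner for small times. Consequently there is a separable II$_1$ factor which has generating sets of arbitrarily large free entropy dimension and no nontrivial weakly coarse deformation. The proof uses one matrix equation with exponentially many uniformly isolated solutions.
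\end{abstract}
\maketitle

Voiculescu's free entropy dimension $\delta_0(X)$ [26] measures the size of the sets of matrices which approximate a finite set $X$ of selfadjoint operators. Jung's hyperfinite inequality [13] was an early contribution to the problem of deciding what this number says about the von Neumann algebra $X''$. By the recent isomorphism of the free group factors [18], the number itself is not an invariant of $X''$. The invariant which survives is Jung's strong $1$-boundedness [14], a property that forces $\delta_0\leq 1$ for every generating set. What remains of the problem is to understand the algebras for which some generating set has $\delta_0>1$.

The evidence suggests that these algebras can be deformed. Shlyakhtenko [23] obtains lower bounds for $\delta_0$ by integrating derivations into the coarse bimodule. For an infinite, finitely presented sofic group $\Gamma$, the algebra $L(\Gamma)$ fails to be strongly $1$-bounded exactly when the first $\ell^2$-Betti number of $\Gamma$ is positive ([24], [28]). Free entropy and deformations with coarse bimodules also lead to many of the same structural results ([5], [20]). One is thus led to ask:

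\begin{quote}
If a II$_1$ factor has a generating set with $\delta_0>1$, must it have a deformation which does not converge uniformly on the unit ball and whose bimodule is coarse, or at least weakly contained in the coarse bimodule?
\end{quote}

\noindent The answer is no. Call a II$_1$ factor \emph{pseudomatricial} if it is elementarily equivalent to an ultraproduct of matrix algebras. We prove that every weakly coarse deformation $(\alpha_t)$ of every pseudomatricial factor $M$ satisfies
\[
\lim_{t\rightarrow 0}\ \sup\{|\alpha_t(a)-a|_2 : a\in M,\ |a|_\infty\leq 1\}=0 .
\]
The deformations in question (Definition 1.1) include the dilations of closable derivations into the coarse bimodule and the usual deformations of free products amalgamated over hyperfinite algebras. On the other hand, some separable pseudomatricial factors have generating sets with $\delta_0$ as large as one likes.

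The closest earlier results known to us are Peterson's theorem that free group factors are not pseudomatricial [21], and the theorem of Ando and Goldbring that matrix ultraproducts have trivial fundamental group [1]. The first is a special case of Corollary 5.4. That matrix ultraproducts contain tuples of large entropy is due to Jekel [11].

The proof rests on a polynomial equation $G_y(x)=h$ in one unitary unknown $x$. For suitable $k\times k$ coefficients it has at least $e^{k^2}$ approximate solutions, and these stay isolated in weakly coarse extensions. A deformation which hardly moves the finitely many coefficients therefore hardly moves any solution, and there are enough solutions to control the whole unit ball. Several ingredients are borrowed. Using separated clusters of solutions to rule out continuous motion is the overlap gap method for random optimization problems [7]. Our count is a pigeonhole version of the Kac--Rice formula. The sensitivity of long words to small perturbations is also central to [18], where it produces flexibility. One estimate in Lemma 2.2 is a form of Herz's majorization principle [9].

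Section 1 fixes terminology and lists the results we quote. Section 2 introduces the equation and shows that its solutions are isolated, and Section 3 counts them. The theorem is proved in Section 4. Section 5 contains the consequences, beginning with the answer to the question above.

\section{Preliminaries}

All von Neumann algebras carry a faithful normal tracial state $\tau$, and all inclusions and homomorphisms are unital and preserve it. We write $\langle a,b\rangle=\tau(b^*a)$, $|a|_2=\langle a,a\rangle^{1/2}$ and $a^\circ=a-\tau(a)1$. The operator norm is $|\cdot|_\infty$, and $|a|=(a^*a)^{1/2}$. The algebra $M_k$ of $k\times k$ matrices has the normalized trace, and $\mu_k$ is the Haar probability measure on its unitary group $U_k$.

A subalgebra $M\subset N$ is \emph{weakly coarse} in $N$ if the $M$-bimodule $L^2(N)\ominus L^2(M)$ is weakly contained in $L^2(M)\otimes L^2(M)$. The case $N=M$ is allowed.

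\begin{definition}
A \emph{weakly coarse deformation} of $M$ consists of a tracial von Neumann algebra $\widetilde M\supset M$ and $*$-homomorphisms $\alpha_t:M\rightarrow\widetilde M$, $0\leq t\leq 1$, such that $\alpha_0=\mathrm{id}$, the map $t\mapsto\alpha_t(a)$ is $|\cdot|_2$-continuous for every $a\in M$, and for every $t$ both $M$ and $\alpha_t(M)$ are weakly coarse in $N_t=(M\cup\alpha_t(M))''$.
\end{definition}

For example, if $M$ is weakly coarse in $\widetilde M$, then any continuous path of automorphisms of $\widetilde M$ starting at the identity restricts to such a deformation.

From continuous logic [6] we use only the theorems of \L o\'s and of L\"owenheim and Skolem. By the first, a sentence whose value in $M_k$ tends to $0$ has value $0$ in every pseudomatricial factor. By the second, every countable subset of $\prod_\omega M_k$ lies in a separable pseudomatricial subfactor. Quantifiers may range over unitaries, since these are the elements $\exp(i\pi(a+a^*)/2)$ with $|a|_\infty\leq1$.

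We also use the following facts, in which $c,C>0$ are universal constants.

\begin{itemize}
\item[(F1)] (Szarek [25]) A ball $B\subset U_k$ of radius $r\leq 1$, for either $|\cdot|_2$ or $|\cdot|_\infty$, satisfies $(r/C)^{k^2}\leq\mu_k(B)\leq (Cr)^{k^2}$.

\item[(F2)] (Concentration, see [17]) If $f:U_k^n\rightarrow\mathbb R$ is $L$-Lipschitz for the metric $(\sum_r|u_r-u_r'|_2^2)^{1/2}$, then $\mathbb P(f\leq\mathbb Ef-t)\leq \exp(-ck^2t^2/L^2)$.

\item[(F3)] (Sudakov, see [16]) If $Z_1,\ldots,Z_n$ are centered and jointly Gaussian, and $\mathbb E(Z_i-Z_j)^2\geq r^2$ for $i\neq j$, then $\mathbb E\max_i Z_i\geq cr\sqrt{\log n}$.

\item[(F4)] Let the free group $\mathbb F_n$ act on the traceless matrices in $(M_k,|\cdot|_2)$ through conjugation by $n$ independent Haar unitaries. By Bordenave and Collins [2], the norm of a fixed $f\in\mathbb C\mathbb F_n$ in this representation converges in probability to its norm in the regular representation. By Haagerup [8], the latter is at most $3\|f\|_{\ell^2}$ if $f$ is supported on reduced words of length two.

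\item[(F5)] (Popa [22]) If $M$ is a II$_1$ factor and $M_0\subset M^\omega$ is separable, then $M^\omega$ contains a Haar unitary free from $M_0$. By iteration it contains a semicircular family free from $M_0$.
\end{itemize}

\section{Isolated Solutions}

Let $q$ be a positive integer, to be fixed in Lemma 3.1, and put
\[
m=1000,\qquad p=2^q,\qquad \epsilon=\frac1{20q},\qquad \rho=10^{-3}p^{-5/2}.
\]
Suppose $N$ is a tracial von Neumann algebra and $y=(y_{ai})$, $1\leq a\leq m$, $1\leq i\leq p+1$, is a family of unitaries in $N$. For a unitary $x\in N$ define
\[
v_{ai}=y_{a1}\,x\,y_{a2}\,x\cdots x\,y_{ai},\qquad w_a=v_{a,p+1},
\]
\[
G_y(x)=\sum_{a=1}^m\sum_{i=1}^p v_{ai}^*(w_a-w_a^*)v_{ai}.
\]
Up to a constant, $G_y$ is the gradient of $x\mapsto\sum_a|w_a-1|_2^2$. For $0\leq l\leq q$ let $\mathcal D_l$ be the partition of $\{1,\ldots,p\}$ into consecutive intervals of length $2^l$, and for $\zeta\in N$ set
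\[
Q_l(\zeta)=\frac1{mp}\sum_{a=1}^m\sum_{I\in\mathcal D_l}\Big|\sum_{i\in I}v_{ai}\zeta v_{ai}^*\Big|_2^2 .
\]
Separating the scalar part of $\zeta$ gives
\begin{equation}\label{scalar}
Q_l(\zeta)=Q_l(\zeta^\circ)+2^l|\tau(\zeta)|^2 .
\end{equation}

\begin{definition}
The unitary $x$ is \emph{regular for $y$ in $N$} if $|w_a-1|_\infty\leq\epsilon$ for all $a$, and
\begin{equation}\label{reg}
\big|Q_l(\zeta)-|\zeta|_2^2\big|\leq\tfrac1{10}|\zeta|_2^2
\end{equation}
for all $0\leq l\leq q$ and all $\zeta\in N$ with $\tau(\zeta)=0$.
\end{definition}

\begin{lemma}
If $x$ and $x'$ are regular for $y$ in $N$ and $|x'-x|_2\leq\rho$, then
\[
|G_y(x')-G_y(x)|_2\geq mp\,|x'-x|_2 .
\]
\end{lemma}

\begin{proof}
Primes will mark the objects attached to $x'$. The element $\xi=x'x^*-1$ is normal and $|\xi|_2=|x'-x|_2$. Let $\widetilde Q_l(\zeta)$ be defined like $Q_l(\zeta)$, with $v_{ai}'\zeta v_{ai}^*$ in place of $v_{ai}\zeta v_{ai}^*$. We first show that
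\begin{equation}\label{compare}
|\widetilde Q_l(\xi)-Q_l(\xi)|\leq\tfrac14|\xi|_2^2\qquad(0\leq l\leq q).
\end{equation}

Fix $l$. Until \eqref{compare} is proved, sums run over the triples $(a,i,j)$ with $i\neq j$ in a common interval of $\mathcal D_l$, and we abbreviate $u=v_{ai}^*v_{aj}$ and $u'=v_{ai}'^*v_{aj}'$. Expanding the squares gives $\widetilde Q_l(\xi)-Q_l(\xi)=B(\xi,\xi)$, where
\[
B(\zeta_1,\zeta_2)=\frac1{mp}\sum\langle (u'-u)\zeta_1u^*,\zeta_2\rangle .
\]
There are at most $mp^2$ terms. Each $u$ is a word with at most $p$ occurrences of $x^{\pm1}$, so $|u'-u|_2\leq p|\xi|_2$. By H\"older's inequality,
\[
|B(\zeta_1,\zeta_2)|\leq p^2|\xi|_2\min\{|\zeta_1|_\infty|\zeta_2|_2,\ |\zeta_1|_2|\zeta_2|_\infty\}.
\]
Put $\theta=(100p^2)^{-1}$ and $\beta=\xi\,1_{(\theta,\infty)}(|\xi|)$. Then $|\xi-\beta|_\infty\leq\theta$, and so
\begin{equation}\label{small}
|B(\xi,\xi)-B(\beta,\beta)|\leq|B(\xi-\beta,\xi)|+|B(\beta,\xi-\beta)|\leq 0.02\,|\xi|_2^2 .
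\end{equation}

To estimate $B(\beta,\beta)$, write $\beta=z\eta$, where $\eta=|\beta|$ and $z$ is a unitary commuting with $\eta$. Then
\begin{align*}
|\langle u'\beta u^*,\beta\rangle|
&=\big|\tau\big(z^*(\eta^{1/2}u'\eta^{1/2})z(\eta^{1/2}u^*\eta^{1/2})\big)\big|\\
&\leq\tfrac12\langle u'\eta u'^*,\eta\rangle+\tfrac12\langle u\eta u^*,\eta\rangle ,
\end{align*}
and the same holds with $u$ in place of $u'$. Since $\eta\leq|\xi|^2/\theta$, we have $p\,\tau(\eta)^2\leq p\rho^2\theta^{-2}|\xi|_2^2=0.01\,|\xi|_2^2$. Hence \eqref{scalar} and \eqref{reg} give
\[
\frac1{mp}\sum\langle u\eta u^*,\eta\rangle=Q_l(\eta)-|\eta|_2^2\leq\tfrac1{10}|\eta|_2^2+p\,\tau(\eta)^2\leq 0.11\,|\xi|_2^2 .
\]
As $x'$ is regular too, this bound also holds for the $u'$. Thus $|B(\beta,\beta)|\leq0.22\,|\xi|_2^2$, which together with \eqref{small} proves \eqref{compare}.

Next we compute $\langle G_y(x')-G_y(x),\xi\rangle$. Fix $a$ and drop it from the notation. Put $\xi_i=v_i'\xi v_i^*$ and $F=w-w^*$. Replacing the occurrences of $x$ by $x'$ one at a time shows that
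\[
T_i:=v_i'v_i^*-1=\sum_{j<i}\xi_j\qquad(1\leq i\leq p+1).
\]
With $T=T_{p+1}$ we have $F'-F=Tw+w'^*T$, and therefore
\[
v_i'\,(v_i'^*F'v_i'-v_i^*Fv_i)\,v_i^*=Tw+w'^*T+F'T_i-T_iF .
\]
So the contribution of the index $a$ to $\langle G_y(x')-G_y(x),\xi\rangle$ is
\[
\langle Tw+w'^*T,T\rangle+\sum_{1\leq j<i\leq p}\langle F'\xi_j-\xi_jF,\xi_i\rangle .
\]
The first term has real part at least $(2-2\epsilon)|T|_2^2$. For the second, write $\xi_I=\sum_{i\in I}\xi_i$. Given $j<i$, exactly one dyadic interval $I$ has $j$ in its left half $I^-$ and $i$ in its right half $I^+$. Since $|F|_\infty,|F'|_\infty\leq2\epsilon$, the second term has absolute value at most
\[
\sum_I4\epsilon\,|\xi_{I^-}|_2|\xi_{I^+}|_2\leq2\epsilon\sum_{l<q}\sum_{I\in\mathcal D_l}|\xi_I|_2^2 .
\]
Summing over $a$ we obtain
\[
\frac1{mp}\re\langle G_y(x')-G_y(x),\xi\rangle\geq(2-2\epsilon)\widetilde Q_q(\xi)-2\epsilon\sum_{l<q}\widetilde Q_l(\xi).
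\]
Let $S=|\xi^\circ|_2^2+p|\tau(\xi)|^2$, so that $S\geq|\xi|_2^2$. By \eqref{scalar}, \eqref{reg} and \eqref{compare}, $\widetilde Q_q(\xi)\geq0.65\,S$ and $\widetilde Q_l(\xi)\leq1.35\,S$ for all $l$. The right hand side above is then at least $(1.9\cdot0.65-0.135)S\geq|\xi|_2^2$. The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\section{Counting Solutions}

On regular unitaries $G_y$ stretches small distances by $mp$, while the traceless parts of its values turn out to have size only $m\sqrt p$. For large $p$ this forces many regular unitaries to have nearly the same image.

\begin{lemma}
One can choose $q$ so that the following holds for all large $k$. There exist $y\in U_k^{m(p+1)}$, $h\in M_k$ with $|h|_\infty\leq mp$, and a finite set $\mathcal C_k\subset U_k$ such that:
\begin{itemize}
\item every $x\in\mathcal C_k$ is regular for $y$ in $M_k$ and $|G_y(x)-h|_2\leq1/k$;
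\item $|x-x'|_2>\rho$ for distinct $x,x'\in\mathcal C_k$;
\item $\#\mathcal C_k\geq e^{k^2}$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $x$ and let the $y_{ai}$ be independent Haar unitaries. Then the $v_{ai}$, $1\leq i\leq p+1$, are independent Haar unitaries as well. On traceless matrices, $Q_l(\zeta)-|\zeta|_2^2$ is the quadratic form of the operator $(mp)^{-1}\sum\Ad(v_{ai}^*v_{aj})$, where the sum involves at most $mp^2$ distinct reduced words of length two in the $v_{ai}$ with $i\leq p$. Since $3/\sqrt m<1/10$, (F4) shows that \eqref{reg} holds for all $l$ with probability at least $1/2$ once $k$ is large. This event is independent of the $w_a$. By (F1) and Fubini's theorem there is a $y$ whose set $\Omega\subset U_k$ of regular unitaries satisfies
\[
\mu_k(\Omega)\geq\tfrac12(\epsilon/C)^{mk^2}.
\]

For $x\in\Omega$ the matrix $G_y(x)$ is skew-adjoint and $|G_y(x)|_\infty\leq mp$. For traceless $\zeta$,
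\begin{align*}
|\langle G_y(x),\zeta\rangle|
&=\Big|\sum_a\Big\langle w_a-w_a^*,\sum_{i\leq p}v_{ai}\zeta v_{ai}^*\Big\rangle\Big|\\
&\leq2\epsilon\sqrt m\,\big(mp\,Q_q(\zeta)\big)^{1/2}\leq m\sqrt p\,|\zeta|_2 .
\end{align*}
Thus $(mp)^{-1}G_y(\Omega)$ lies in the product of an interval of radius $1$ and a Euclidean ball of radius $p^{-1/2}$ and real dimension $k^2-1$. Put $r=(mpk)^{-1}$. Covering each factor by balls of radius $r/4$, with the usual volume bound, we can split this product into at most
\[
\frac{12}{r}\left(\frac{12}{r\sqrt p}\right)^{k^2-1}=\sqrt p\left(\frac{12}{r\sqrt p}\right)^{k^2}
\]
pieces of diameter less than $r$.

By (F1), a maximal $r$-separated subset of $\Omega$ has at least $\mu_k(\Omega)(Cr)^{-k^2}$ elements. It therefore has a subset $\mathcal C_k$ which $(mp)^{-1}G_y$ maps into a single piece, with
\[
\#\mathcal C_k\geq\frac1{2\sqrt p}\left(\frac{\epsilon^m\sqrt p}{12\,C^{m+1}}\right)^{k^2}.
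\]
Now $\epsilon^m\sqrt p=2^{q/2}(20q)^{-m}$ tends to infinity with $q$. Fix $q$ so that the expression in parentheses is at least $3$. Then $\#\mathcal C_k\geq e^{k^2}$ for large $k$. Distinct $x,x'\in\mathcal C_k$ satisfy
\[
|G_y(x')-G_y(x)|_2<mpr\leq mp\,|x'-x|_2,
\]
so $|x'-x|_2>\rho$ by Lemma 2.2. Since $mpr=1/k$, we may take $h=G_y(x_0)$ for any $x_0\in\mathcal C_k$.
\end{proof}

From now on $q$ is fixed, so $p$, $\epsilon$ and $\rho$ are absolute constants. The next lemma says that a bounded number of translates of $\mathcal C_k$ detect every contraction. It is proved by the net and concentration argument familiar from Dvoretzky's theorem.

\begin{lemma}
There is a $\kappa>0$ with the following property. For every $s>0$ there is an $n\in\mathbb N$ such that, for all large $k$, one can find $g_1,g_1',\ldots,g_n,g_n'\in U_k$ satisfying
\[
\max_{1\leq r\leq n}\ \max_{x\in\mathcal C_k}|\langle b,g_rxg_r'\rangle|\geq\kappa|b|_2^2-s
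\]
for every $b\in M_k$ with $|b|_\infty\leq1$.
\end{lemma}

\begin{proof}
Define seminorms on $M_k$ by $\nu(b)=\max_{x\in\mathcal C_k}|\langle b,x\rangle|$ and $\bar\nu(b)=\mathbb E\,\nu(g^*bg'^*)$, where $g,g'$ are independent Haar unitaries. Both are dominated by $|\cdot|_2$, and $\bar\nu$ is invariant under left and right multiplication by unitaries. The average of the unitary conjugates of $|b|$ is $\tau(|b|)1$, and every contraction is an average of unitaries. Hence
\[
\tau(|b|)\,\bar\nu(1)\leq\bar\nu(b)\leq|b|_\infty\,\bar\nu(1).
\]
Let $Z$ have independent centered complex Gaussian entries of variance $1/k$. Its law is invariant under left and right multiplication by unitaries, and $\mathbb E|Z|_\infty$ is bounded independently of $k$. The variance of $\re\langle Z,x-x'\rangle$ is $|x-x'|_2^2/2k^2$. So (F3) and Lemma 3.1 give
\[
c\rho/\sqrt2\leq\mathbb E\,\nu(Z)=\mathbb E\,\bar\nu(Z)\leq\bar\nu(1)\,\mathbb E|Z|_\infty .
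\]
It follows that $\bar\nu(1)\geq\kappa$ for some $\kappa>0$ independent of $k$. Then $\bar\nu(b)\geq\kappa|b|_2^2$ for every contraction $b$.

Choose the $g_r,g_r'$ independently from Haar measure and put
\[
f(b)=\frac1n\sum_{r=1}^n\nu(g_r^*bg_r'^*).
\]
For a fixed contraction $b$ this is a $\sqrt{2/n}$-Lipschitz function on $U_k^{2n}$ with mean $\bar\nu(b)$. By (F2), $f(b)\leq\bar\nu(b)-s/2$ with probability at most $\exp(-cns^2k^2/8)$. The set of contractions has an $s/4$-net of size at most $(1+8/s)^{2k^2}$. If $n$ is large in terms of $s$, some choice of the unitaries therefore satisfies $f(b)>\bar\nu(b)-s/2$ on the whole net. Both $f$ and $\bar\nu$ are $1$-Lipschitz in $b$, so $f(b)\geq\bar\nu(b)-s$ for all contractions.
\end{proof}

\section{The Theorem}

In a pseudomatricial factor we can only expect approximate regular solutions, so we need to measure the error. For $x,y,h$ in a tracial von Neumann algebra $N$ write
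\[
R_l(\zeta)=\big|Q_l(\zeta)-|\zeta|_2^2\big|-\tfrac1{10}|\zeta|_2^2,
\]
and let $d_N(x;y,h)$ be the largest of the three numbers
\[
|G_y(x)-h|_2,\qquad\max_a\inf_{|z|_\infty\leq1}|w_a-1-\epsilon z|_2,\qquad\max_l\sup_{|\zeta|_\infty\leq1}R_l(\zeta^\circ),
\]
where $z$ and $\zeta$ range over $N$. This is a formula of continuous logic. It vanishes exactly when $x$ is regular for $y$ in $N$ and $G_y(x)=h$.

\begin{lemma}
If $M$ is a II$_1$ factor which is weakly coarse in $N$, and $x,y,h$ belong to $M$, then $d_N(x;y,h)\leq5\,d_M(x;y,h)$.
\end{lemma}

\begin{proof}
Write $d=d_M(x;y,h)$. Only the third number can increase when we pass to $N$. Fix $l$ and a contraction $\zeta\in N$, and put $\zeta^\perp=\zeta-E_M(\zeta)$. The forms $Q_l$ and $|\cdot|_2^2$ are additive over the decomposition $\zeta^\circ=E_M(\zeta)^\circ+\zeta^\perp$. Hence $R_l(\zeta^\circ)\leq d+R_l(\zeta^\perp)$, and it suffices to prove $R_l(\zeta^\perp)\leq4d$.

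The quantity $R_l(\eta)$ makes sense for a vector $\eta$ in any $M$-bimodule. It is a continuous function of finitely many values of the coefficient $(a,b)\mapsto\langle a\eta b,\eta\rangle$. Call $\lambda,\lambda'\in L^1(M)_+$ the marginals of $\eta$ if $\langle a\eta,\eta\rangle=\tau(a\lambda)$ and $\langle\eta a,\eta\rangle=\tau(a\lambda')$ for all $a\in M$. The marginals $\lambda_0,\lambda_0'$ of $\zeta^\perp$ are bounded by $E_M(\zeta\zeta^*)$ and $E_M(\zeta^*\zeta)$, hence by $1$.

By weak containment, the coefficient of $\zeta^\perp$ is a pointwise limit of coefficients of vectors
\begin{equation}\label{alg}
\eta=\bigoplus_r\sum_ja_{rj}\otimes b_{rj}\in\bigoplus_rL^2(M)\otimes L^2(M),
\end{equation}
where the sums are finite and $a_{rj},b_{rj}\in M$. These coefficients form a convex set, and their marginals converge weakly in $L^1(M)$ to $\lambda_0,\lambda_0'$. By the Hahn--Banach theorem we may assume that the marginals converge in norm.

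Put $e=\max(\lambda,1)^{-1/2}$ and $e'=\max(\lambda',1)^{-1/2}$. The marginals of $e\eta e'$ are bounded by $1$. Moreover
\[
\|(1-e)\eta\|^2=\tau((1-e)^2\lambda)\leq\tau((\lambda-1)_+)\leq\tau(|\lambda-\lambda_0|)\rightarrow0,
\]
and likewise on the right. So it is enough to prove $R_l(\eta)\leq4d$ for a vector \eqref{alg} whose marginals are bounded by $1$.

Let $M_0\subset M$ be a separable subalgebra containing $x$, $y$ and all $a_{rj},b_{rj}$. By (F5) there is a standard semicircular family $(s_r)$ in $M^\omega$ which is free from $M_0$. The element $z=\sum_{r,j}a_{rj}s_rb_{rj}$ has trace $0$ and has the same coefficient as $\eta$ on $M_0\times M_0$.

To bound its norm, use the Fock space model $s_r=\ell_r+\ell_r^*$, in which $\ell_r^*a\ell_{r'}=\delta_{rr'}\tau(a)$ for $a\in M_0$. There $z=z_1+z_2$ with $z_1=\sum a_{rj}\ell_rb_{rj}$ and $z_2=\sum a_{rj}\ell_r^*b_{rj}$. One computes $z_1^*z_1=\lambda'$ and $z_2z_2^*=\lambda$, so $|z|_\infty\leq2$. Representing $z$ by elements $z^{(i)}\in M$ of norm at most $2$, we conclude that
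\[
R_l(\eta)=R_l(z)=\lim_{i\rightarrow\omega}R_l\big((z^{(i)})^\circ\big)\leq4d .\qedhere
\]
\end{proof}

\begin{rt}
Let $(\alpha_t)$ be a weakly coarse deformation of a pseudomatricial II$_1$ factor $M$. Then
\[
\lim_{t\rightarrow0}\ \sup_{|a|_\infty\leq1}|\alpha_t(a)-a|_2=0 .
\]
Moreover, for all sufficiently small $t$ there is a unitary $u_t\in N_t$ such that $\alpha_t(a)=u_tau_t^*$ for all $a\in M$.
\end{rt}

\begin{proof}
Fix $0<s\leq\rho$ and let $n$ be given by Lemma 3.2. Consider the sentence
\[
\inf_{y,g,g',h}\ \sup_b\ \inf_x\ \max\Big\{d(x;y,h),\ \kappa|b|_2^2-s-\max_{r\leq n}|\langle b,g_rxg_r'\rangle|\Big\},
\]
where $x$ and the entries of $y,g,g'$ are unitaries, $|h|_\infty\leq mp$ and $|b|_\infty\leq1$. By Lemmas 3.1 and 3.2 its value in $M_k$ lies in $[0,1/k]$ for large $k$. So its value in $M$ is $0$.

For each $j\in\mathbb N$ we can thus choose $y^j,g^j,g'^j,h^j$ in $M$ with the following property. If
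\[
\mathcal S_j=\{x\in M\text{ unitary}:d_M(x;y^j,h^j)\leq1/j\},
\]
then for every contraction $b\in M$ there are $x\in\mathcal S_j$ and $r\leq n$ such that
\begin{equation}\label{norming}
\kappa|b|_2^2\leq s+1/j+|\langle b,g_r^jxg_r'^j\rangle| .
\end{equation}
Choose $t_j>0$ so that, for $t\leq t_j$, the map $\alpha_t$ moves each of the finitely many entries of $y^j,g^j,g'^j,h^j$ by at most $1/j$ in $|\cdot|_2$.

We claim that for all large $j$,
\begin{equation}\label{trapped}
|\alpha_t(x)-x|_2<s\qquad\text{for all }x\in\mathcal S_j\text{ and }t\leq t_j .
\end{equation}
Suppose this fails for all $j$ in an infinite set $J$. By the intermediate value theorem, for $j\in J$ there are $x_j\in\mathcal S_j$ and $t(j)\leq t_j$ with $|\alpha_{t(j)}(x_j)-x_j|_2=s$. Apply Lemma 4.1 to the two subfactors $M$ and $\alpha_{t(j)}(M)$ of $N_{t(j)}$. It shows that $d_{N_{t(j)}}$ is at most $5/j$ both at $(x_j;y^j,h^j)$ and at the image of this tuple under $\alpha_{t(j)}$.

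Let $N$ be the ultraproduct of the $N_{t(j)}$ along a free ultrafilter on $J$. The sequences $(y^j)$ and $(\alpha_{t(j)}(y^j))$ define the same tuple $y$ in $N$, and similarly we get a single element $h$. Put $x=(x_j)$ and $x'=(\alpha_{t(j)}(x_j))$. Then $d_N(x;y,h)=d_N(x';y,h)=0$. So $x$ and $x'$ are regular for $y$ in $N$, $G_y(x)=G_y(x')$, and $|x'-x|_2=s\in(0,\rho]$. This contradicts Lemma 2.2 and proves \eqref{trapped}.

Fix $j\geq1/s$ for which \eqref{trapped} holds, and let $t\leq t_j$. Regard $D=\alpha_t-\mathrm{id}$ as an operator from $L^2(M)$ to $L^2(\widetilde M)$. Its adjoint is $D^*=\alpha_t^{-1}\circ E_{\alpha_t(M)}-E_M$. Given a contraction $a\in M$, the element $b=\frac14D^*Da$ is therefore a contraction in $M$. Let $x$ and $r$ be as in \eqref{norming} and put $z=g_r^jxg_r'^j$. Then $|Dz|_2\leq3s$, whence
\[
\kappa|b|_2^2\leq2s+\tfrac14|\langle Da,Dz\rangle|\leq4s .
\]
Consequently
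\[
|\alpha_t(a)-a|_2^2=4\langle b,a\rangle\leq4|b|_2\leq8\sqrt{s/\kappa}.
\]
This holds for all contractions $a$ and all $t\leq t_j$. As $s$ was arbitrary and $\kappa$ does not depend on it, the first assertion follows.

For the second, we first check that $M'\cap N_t=\mathbb C1$. Let $\zeta\in M'\cap N_t$ be a traceless contraction. For any $x\in\mathcal S_j$ we have $Q_q(\zeta)=p|\zeta|_2^2$, so Lemma 4.1 gives $(p-1.1)|\zeta|_2^2\leq5/j$. Letting $j\rightarrow\infty$ shows that $\zeta=0$.

Now take $t$ so small that $|\alpha_t(u)u^*-1|_2\leq1/2$ for all unitaries $u\in M$. The element $v$ of least $|\cdot|_2$ norm in the closed convex hull of the $\alpha_t(u)u^*$ is nonzero, lies in $N_t$, and satisfies $\alpha_t(u)v=vu$ for all $u$. Then $v^*v\in M'\cap N_t$ is a nonzero scalar, so a multiple of $v$ is the required unitary.
\end{proof}

\section{Five Corollaries}

We begin with the question from the introduction. The entropy estimate in the next proof is a version of Jekel's argument in [11].

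\begin{corollary}
There is a separable II$_1$ factor $M$ with the following properties.
\begin{itemize}
\item Every weakly coarse deformation of $M$ converges uniformly on the unit ball.
\item For every $n$ there is a finite set $X_n$ of selfadjoint elements in $M$ such that $\delta_0(X_n\cup Y)\geq n$ for every finite set $Y$ of selfadjoint elements in $M$.
\end{itemize}
In particular, $M$ has finite generating sets of arbitrarily large free entropy dimension, and it is not strongly $1$-bounded.
\end{corollary}

\begin{proof}
Fix $n$. Let $B_k$ be the set of $n$-tuples of selfadjoint contractions in $M_k$, with normalized Lebesgue measure. A random point of the $|\cdot|_2$ unit ball of $M_k^{sa}$ has bounded operator norm with high probability. Hence, for a universal $C'$, a $|\cdot|_2$ ball of radius $r$ meets $B_k$ in a set of measure at most $(C'r)^{nk^2}$.

Consider the functions on $\bigcup_kB_k$ of the form
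\[
f(\xi)=\min_\eta\max_P|\tau(P(\xi,\eta))-c_P| .
\]
Here $\eta$ ranges over the selfadjoint $n'$-tuples in $M_k$ with norms at most $R$, $P$ ranges over the monomials of degree at most $L$, $n',R,L\in\mathbb N$, and $c_P\in\mathbb Q+i\mathbb Q$. There are countably many such functions $f_1,f_2,\ldots$, each bounded uniformly in $k$. If $j(k)\rightarrow\infty$ slowly enough, $B_k$ can be split into at most $k$ Borel sets on each of which $f_1,\ldots,f_{j(k)}$ oscillate by at most $1/j(k)$. Choose one such set $A_k$ of measure at least $1/k$ and a point $\xi_k\in A_k$. Let $X_n$ be the tuple $(\xi_k)$ in $\mathcal Q=\prod_\omega M_k$.

Let $Y$ be a finite selfadjoint tuple in $\mathcal Q$ with norms less than $R\in\mathbb N$, and let $L\in\mathbb N$ and $\gamma>0$. Take the function $f$ whose constants $c_P$ are within $\gamma/4$ of the moments of $X_n\cup Y$. For $\omega$-almost all $k$ we have $f(\xi_k)<\gamma/2$, and then $f<3\gamma/4$ on $A_k$. For these $k$, the projection of the microstate space $\Gamma_R(X_n\cup Y;L,k,\gamma)$ to the first $n$ coordinates contains $A_k$. So at least $k^{-1}(C'r)^{-nk^2}$ balls of radius $r$ are needed to cover the microstate space. The covering number formula for $\delta_0$ in [12] now gives
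\[
\delta_0(X_n\cup Y)\geq\limsup_{r\rightarrow0}\frac{-n\log(C'r)}{|\log r|}=n .
\]

Let $M$ be a separable pseudomatricial subfactor of $\mathcal Q$ containing every $X_n$. The Rigidity Theorem gives the first property. For the last sentence, every separable II$_1$ factor is generated by a pair $Y$ of selfadjoint elements [19], and then each $X_n\cup Y$ generates $M$. This is our only use of [19].
\end{proof}

In the remaining corollaries $M$ is any separable pseudomatricial II$_1$ factor, for instance the one just constructed.

\begin{corollary}
Let $\partial$ be a densely defined, closable, real derivation from $M$ into $(L^2(M)\otimes L^2(M))^{\oplus\infty}$. Then $\phi_t=\exp(-t\partial^*\bar\partial)$ converges to the identity uniformly in $|\cdot|_2$ on the unit ball of $M$ as $t\rightarrow0$. If $\partial$ vanishes on a selfadjoint element with diffuse distribution, then $\partial=0$.
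\end{corollary}

\begin{proof}
We use Dabrowski's dilation theorem [3], in the form recorded in [4, Theorem 3.1] and [5, Section 7]. It provides a tracial algebra $\widetilde M\supset M$, a continuous one-parameter group $(\alpha_t)$ of automorphisms of $\widetilde M$, and an automorphism $\beta$ fixing $M$ pointwise, with $\beta\alpha_t=\alpha_{-t}\beta$. For $t\geq0$ one has $E_M\circ\alpha_t=\phi_t$ on $M$, and $L^2(N_t)\ominus L^2(M)$ embeds in a multiple of the coarse $M$-bimodule. The automorphism $\alpha_t\beta$ interchanges $M$ and $\alpha_t(M)$, so $\alpha_t(M)$ is weakly coarse in $N_t$ too. The Rigidity Theorem applies and gives the first assertion.

Suppose $\partial(a)=0$, where $a=a^*$ is diffuse. Then $\phi_t(a)=a$, so $\alpha_t(a)=a$, and for small $t>0$ the unitary $u_t$ commutes with $a$. No nonzero vector in a multiple of the coarse bimodule commutes with $a$, so $u_t\in M$. Thus $\phi_t=\Ad u_t$ is both unitary and positive on $L^2(M)$. It follows that $\phi_t=\mathrm{id}$ and $\partial=0$.
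\end{proof}

\begin{corollary}
No finite selfadjoint generating set of $M$ has finite free Fisher information.
\end{corollary}

\begin{proof}
Suppose $x_1,\ldots,x_n$ is such a set. Since $M$ is not abelian, $n\geq2$. By [27], $x_2$ is diffuse and the free difference quotient with respect to $x_1$ is closable. This derivation is real and nonzero and it vanishes on $x_2$, contrary to Corollary 5.2.
\end{proof}

\begin{corollary}
Suppose $M=P_1*_BP_2$, where $B$ is hyperfinite. If $P_1$ has no hyperfinite direct summand, or if $B=\mathbb C$ and $P_1$ is diffuse, then $P_2=B$.
\end{corollary}

\begin{proof}
We use the deformation of Ioana, Peterson and Popa [10]. Let $\widetilde M=M*_B(B\bar\otimes L(\mathbb Z))$ and let $z\in L(\mathbb Z)$ be a semicircular element. Let $\alpha_t$ be the automorphism of $\widetilde M$ which is the identity on $P_1$ and is $\Ad e^{itz}$ on $P_2*_B(B\bar\otimes L(\mathbb Z))$. The $M$-bimodule $L^2(\widetilde M)\ominus L^2(M)$ has the form $L^2(M)\otimes_B\mathcal K$. It is weakly contained in the coarse bimodule because $B$ is hyperfinite.

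For small $t>0$ the Rigidity Theorem gives a unitary $u_t$ implementing $\alpha_t$ on $M$, and $u_t$ commutes with $P_1$. Under either hypothesis $L^2(\widetilde M)\ominus L^2(M)$ has no nonzero $P_1$-central vector. So $u_t\in M$ and $\alpha_t(M)=M$. But if $a\in P_2$ and $E_B(a)=0$, then $E_M(\alpha_t(a))=|\tau(e^{itz})|^2a$, where $|\tau(e^{itz})|<1$. Comparing norms gives $a=0$.
\end{proof}

\begin{corollary}
Two automorphisms of $M$ joined by a pointwise continuous path differ by an inner automorphism. In particular, every continuous one-parameter group of automorphisms of $M$ consists of inner automorphisms.
\end{corollary}

\begin{proof}
Apply the Rigidity Theorem with $\widetilde M=M$ on both sides of each point of the path. It shows that the image of the path in $\mathrm{Out}(M)$ is locally constant.
\end{proof}

\begin{remark}
The factor of Corollary 5.1 does not have property (T), by [15], so the theorem does not extend to arbitrary sequences of completely positive maps. Note also that Corollary 5.2 concerns derivations defined on $M$ itself. Peterson's definition of $L^2$-rigidity [20] allows derivations defined on any tracial algebra containing $M$. Lemma 4.1 is not available for such inclusions, and we do not know whether separable pseudomatricial factors are $L^2$-rigid in that stronger sense.
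\end{remark}

\end{document}
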